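\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\usepackage{hyperref}
\setenumerate{label={\normalfont(\roman*)}}

\newtheorem{mainresult}{Theorem}
\newtheorem{maincorollary}[mainresult]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BB}{\mathrm{BB}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\sm}{sum}

\begin{document}

\title{Recognizing and classifying Bestvina--Brady groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Bestvina--Brady group, right-angled Artin group, dually chordal, maximum weight spanning tree, isomorphism problem, twist}

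\begin{abstract}
The Bestvina--Brady group of a connected graph is assembled from right-angled Artin groups, one for each closed neighborhood. We prove that it is itself a right-angled Artin group if and only if it is an Artin group, if and only if the graph is dually chordal. The proof carries the maximum weight description of clique graphs of locally chordal graphs over to bases of the abelianization.

We then classify all finitely generated Bestvina--Brady groups: two connected graphs define isomorphic groups if and only if they are related by a sequence of \emph{twists}, which generalize Whitney twists at separating edges. These results solve the RAAG recognition problem and the graph isomorphism problem for Bestvina--Brady groups of connected graphs, as posed by Chang and Ruffoni. We assume neither a bound on the dimension nor finite presentability.
\end{abstract}

\maketitle

\section{Introduction}

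Take a tree $T$, choose some of its subtrees, and turn each of them into a clique. Suppose that every maximal clique of the resulting graph $\Gamma$ is again a subtree of $T$. Then the Bestvina--Brady group of $\Gamma$ has a very simple presentation: the generators are the edges of $T$, and two of them commute when they lie in a common clique. So the tree certifies that this group is a right-angled Artin group.

Every graph has such trees locally, since the star centered at $v$ serves for the closed neighborhood of $v$. If the whole group is a right-angled Artin group, must there be a single tree that serves at all vertices? An abstract isomorphism gives no immediate reason to expect one, because it need not take generators to anything resembling edges. We show that the tree exists nevertheless. We then go on to determine when two Bestvina--Brady groups are isomorphic.

Here are the definitions. The \emph{right-angled Artin group} (\emph{RAAG}) $A_\Gamma$ of a finite graph $\Gamma$ is generated by $V(\Gamma)$, subject to $uv=vu$ for all edges $uv$. The \emph{Bestvina--Brady group} $\BB_\Gamma$ is the kernel of the homomorphism $A_\Gamma\to\Z$ that sends every vertex to $1$. It is finitely generated exactly when $\Gamma$ is connected, and finitely presented exactly when the flag complex of $\Gamma$ is simply connected \cite{BB97}. A \emph{cone} is a graph $\Gamma$ with a vertex $o$ adjacent to all others; in this case $v\mapsto vo^{-1}$ defines an isomorphism $A_{\Gamma-o}\to\BB_\Gamma$. A connected graph is \emph{dually chordal} if it has a spanning tree in which each of its maximal cliques induces a subtree; see \cite{SB94,BDCV98} for equivalent definitions. We write $\gr_\Q(G)$ for the graded Lie algebra of the lower central series of a group $G$, tensored with $\Q$.

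\begin{mainresult}\label{main:recognition}
For a finite connected graph $\Gamma$, the following are equivalent:
\begin{enumerate}
\item $\Gamma$ is dually chordal.
\item $\BB_\Gamma$ is isomorphic to a right-angled Artin group.
\item $\BB_\Gamma$ is isomorphic to an Artin group.
\item $\gr_\Q(\BB_\Gamma)\cong\gr_\Q(A_X)$ as graded Lie algebras, for some graph $X$.
\end{enumerate}
\end{mainresult}

Let $uv$ be an edge of $\Gamma$, and let $V(\Gamma)\setminus\{u,v\}$ be the disjoint union of sets $U$ and $W$. We call $(u,v,U,W)$ a \emph{twist} of $\Gamma$ if
\[
\text{both ends of every $U$--$W$ edge are adjacent to both $u$ and $v$.}
\]
The \emph{twisted graph} $\Gamma^*$ arises from $\Gamma$ by exchanging the neighbors of $u$ in $U$ with the neighbors of $v$ in $U$. Two graphs are \emph{twist-equivalent} if finitely many twists turn one into a graph isomorphic to the other.

\begin{mainresult}\label{main:classification}
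For finite connected graphs $\Gamma$ and $\Delta$, the following are equivalent:
\begin{enumerate}
\item $\BB_\Gamma\cong\BB_\Delta$.
\item $\Gamma$ and $\Delta$ are twist-equivalent.
\end{enumerate}
\end{mainresult}

Chang and Ruffoni ask which graphs define isomorphic Bestvina--Brady groups, and which define RAAGs \cite[Problems~1.1 and~1.2]{CR26}. Theorems~\ref{main:classification} and~\ref{main:recognition} answer these questions for all finitely generated Bestvina--Brady groups. We now explain the two proofs.

\subsection{Recognition via maximum weight spanning trees}
The idea behind Theorem~\ref{main:recognition} comes from the work of Abrishami and Knappe on locally chordal graphs \cite{AK25}. They show that clique trees of the individual neighborhoods can be combined into one global object, and that the objects obtained in this way are the ones of maximum weight \cite[\S8.2]{AK25}. The reason is a double counting: the total weight is a sum of edge numbers of local forests, so it attains its upper bound exactly when all these forests are connected. For chordal graphs the weight characterization goes back to \cite{BG81,Ga87}, and a version for the spanning trees of dually chordal graphs is also known, see e.g.\ \cite{DG14}.

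We turn the maximum weight into an invariant of the group. A vector in $H_1(\BB_\Gamma;\Q)$ is weighted by the dimension of its centralizer, less one. A first double counting shows that, in a RAAG, the bases of maximum weight are exactly the right-angled ones. We show that one such basis consists of the edges of a spanning tree of $\Gamma$. A second double counting then shows that this tree is connected on every closed neighborhood.

\subsection{Classification via twists}
To find the spanning tree, we have to understand when the difference of two non-adjacent vertices can imitate an edge (Lemma~\ref{lem:nonedge}). The same lemma lets us replace a group isomorphism by a linear isomorphism of the rational abelianizations that matches the maximal cliques of the two graphs (Section~\ref{sec:straight}). Given such a map, we decompose both graphs along trees into prime pieces. We first twist until corresponding pieces agree, and then until they are glued in the same way (Section~\ref{sec:twisting}).

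\subsection{Further results: Algorithms and rigidity}
Dually chordal graphs can be recognized in linear time \cite{BDCV98}. Twists do not change the vertex set, so the graphs obtainable from a given one by twists can be listed. This gives:

\begin{maincorollary}
Given finite connected graphs $\Gamma$ and $\Delta$, one can decide whether $\BB_\Gamma\cong\BB_\Delta$, and one can decide in linear time whether $\BB_\Gamma$ is a RAAG.
\end{maincorollary}

A graph is determined by its group if all its twists have $U$ or $W$ empty. For example:

\begin{maincorollary}\label{cor:manifold}
Let $\Gamma$ be the graph of a flag triangulation of a closed connected manifold. If $\Delta$ is a finite graph with $\BB_\Delta\cong\BB_\Gamma$, then $\Delta\cong\Gamma$.
\end{maincorollary}

\subsection{Comparison to earlier work}
Droms \cite{Dr87} proved that a RAAG determines its graph. Papadima and Suciu \cite{PS07} observed that Bestvina--Brady groups do not, and found finitely presented ones that are not Artin groups. Chang and Ruffoni solved the recognition problem for flag complexes of dimension two \cite{CR22}, and recently proved the implication (i)$\to$(ii) of Theorem~\ref{main:recognition} in all dimensions \cite[Theorem~1.6]{CR26}. What is new in Theorem~\ref{main:recognition} is the converse.

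A twist without $U$--$W$ edges is a Whitney twist at an edge. Chang and Ruffoni showed that these preserve finitely presented Bestvina--Brady groups of biconnected graphs, but do not account for all isomorphisms \cite[Proposition~2.2 and Theorem~1.4]{CR26}. By an example of Lei, general Whitney twists can change the group \cite[Remark~2.3]{CR26}. Our twists are those of Vertigan and Whittle \cite{VW97} for the hypergraph of maximal cliques, restricted to adjacent $u$ and $v$. Theorem~\ref{thm:twisting} is a variant of their $2$-isomorphism theorem for hypergraphs. Since we must avoid non-adjacent pairs, we prove it from scratch.

Lei \cite{Le26} studied the automorphisms of a fixed group $\BB_\Gamma$. That paper already uses the cycle space as in Lemma~\ref{lem:cycles}, relations of degree three, and the interaction of pure factors with the Dicks--Leary relations.

\subsection{Notation \& conventions}
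Graphs are finite and simple, and Artin groups have finite rank. Both theorems are trivial for one-vertex graphs, so from now on $\Gamma$ and $\Delta$ are connected graphs with at least two vertices. Their vertex sets are $V$ and $V'$. We write $N(v)$ and $N[v]$ for open and closed neighborhoods, and $S^\perp:=\bigcap_{v\in S}N[v]$ for a set $S$ of vertices; thus $\emptyset^\perp$ is the whole vertex set. The empty set counts as a clique.

The vector space with basis $S$ is $\Q^S$. A vector $x\in\Q^S$ has coordinates $x_v$, support $\supp x$, and coordinate sum $\sm(x)$. We set
\[
\Lambda(S):=\{x\in\Q^S\mid \sm(x)=0\}.
\]
Note that $\Lambda(S)\cap\Lambda(S')=\Lambda(S\cap S')$, and that $\Lambda(S)$ determines $S$ if $|S|\geq2$. We regard a linear form $f$ on $\Lambda(S)$ as a function on $S$, defined up to an additive constant by $f(u)-f(v)=f(u-v)$. The indicator functions of a set $A$ and of a vertex $v$ are $1_A$ and $1_v$.

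\section{Bestvina--Brady groups \& their Lie algebras}

In this section we recall two theorems from the literature and prove the lemma on non-edges that both main results rely on.

\subsection{Background: Presentations and the lower central series}

\begin{theorem}[Dicks--Leary \cite{DL99}]\label{thm:DL}
The group $\BB_\Gamma$ has a presentation with a generator $uv^{-1}$ for each oriented edge $(u,v)$, and a relation $e_1^n\cdots e_\ell^n=1$ for each closed walk $e_1,\dots,e_\ell$ and each $n\in\Z$.
\end{theorem}

For a graph $X$, let $\fa_X$ be the rational Lie algebra generated by $V(X)$ subject to $[u,v]=0$ for all edges $uv$. It is graded by degree, and more finely by multidegree in the generators. In degree two it has a basis consisting of one bracket $[u,v]$ for each non-edge $uv$. Let $\fb_\Gamma\subseteq\fa_\Gamma$ be the sum of $\Lambda(V)$ and all components of degree at least two.

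\begin{theorem}[{\cite[Proposition~4.2, Theorems~5.1 and~5.6]{PS07}}]\label{thm:PS}
For every graph $X$ we have $\gr_\Q(A_X)=\fa_X$. For connected $\Gamma$, the inclusion $\BB_\Gamma\to A_\Gamma$ identifies $\gr_\Q(\BB_\Gamma)$ with $\fb_\Gamma$. In particular, $\fb_\Gamma$ is generated by $\Lambda(V)$.
\end{theorem}

Let $R_\Gamma\subseteq\bigwedge^2\Lambda(V)$ be the kernel of the bracket. By Theorem~\ref{thm:PS}, every isomorphism $\BB_\Gamma\to\BB_\Delta$ carries $R_\Gamma$ to $R_\Delta$.

\begin{lemma}\label{lem:cycles}
The space $R_\Gamma$ is spanned by the elements $\sum_j v_j\wedge v_{j+1}$, where $v_0v_1\dots v_\ell$ is a closed walk. Its dimension is $|E(\Gamma)|-|V|+1$.
\end{lemma}

\begin{proof}
On $\bigwedge^2\Q^V$, the kernel of the bracket is spanned by the $u\wedge v$ with $uv\in E(\Gamma)$. The subspace $\bigwedge^2\Lambda(V)$ is the kernel of the boundary map $u\wedge v\mapsto v-u$. So $R_\Gamma$ is the cycle space of $\Gamma$.
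\end{proof}

For a closed walk $\gamma=v_0v_1\dots v_\ell$ and functions $f,g$ on its vertices, put
\[
\area_\gamma(f,g):=\sum_j\big(f(v_j)g(v_{j+1})-f(v_{j+1})g(v_j)\big)=\sum_j\big(f(v_j)+f(v_{j+1})\big)\big(g(v_{j+1})-g(v_j)\big).
\]
Let $\psi\colon\Lambda(V)\to\Lambda(V')$ be linear, with coordinate functions $f_y$ for $y\in V'$. By Lemma~\ref{lem:cycles}, $\psi$ carries $R_\Gamma$ into $R_\Delta$ if and only if
\begin{equation}\label{eq:area}
\area_\gamma(f_y,f_z)=0\quad\text{for all closed walks $\gamma$ in $\Gamma$ and all non-edges $yz$ of $\Delta$.}
\end{equation}

\subsection{Interplay: Centralizers \& non-edges}
For $x\in\Lambda(V)$, let $C(x):=\{x'\in\Lambda(V)\mid[x,x']=0\}$.

\begin{lemma}\label{lem:centralizer}
Let $0\neq x\in\Lambda(V)$ have support $S$, and let $S_1,\dots,S_k$ be the vertex sets of the components of the complement of $\Gamma[S]$. A vector in $\Q^V$ commutes with $x$ if and only if it vanishes outside $S\cup S^\perp$ and is a multiple of $x$ on each $S_i$. In particular:
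\begin{enumerate}
\item If $S$ is a clique, then $C(x)=\Lambda(S^\perp)$.
\item If $uv$ is a non-edge, then $C(u-v)=\Q(u-v)\oplus\Lambda(N(u)\cap N(v))$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $[x,x']=0$ if and only if $x_ax'_b=x_bx'_a$ for every non-edge $ab$. This says $x'_a/x_a=x'_b/x_b$ if $a,b\in S$, it says $x'_b=0$ if only $a\in S$, and it is vacuous if $a,b\notin S$.
\end{proof}

\begin{lemma}\label{lem:nonedge}
Let $\varphi\colon\fb_\Gamma\to\fb_\Delta$ be a graded isomorphism, and let $yy'$ be a non-edge of $\Delta$ with $S:=N(y)\cap N(y')\neq\emptyset$. If the support of $x:=\varphi^{-1}(y-y')$ is a clique, then some vertex of $S$ is adjacent to all other vertices of $S$.
\end{lemma}

\begin{proof}
Put $Z:=(\supp x)^\perp$, so that $C(x)=\Lambda(Z)$.

\setcounter{claim}{0}
\begin{claim}
Every $c\in\fa_\Gamma$ of degree two that commutes with $x$ lies in $[\Q^Z,\Q^Z]$.
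\end{claim}

Let $c_{ab}$ denote the coefficient of $[a,b]$ in $c$. Suppose that $c_{ab}\neq0$ for a non-edge $ab$ with $a\notin Z$. Choose $w\in\supp x$ with $a\notin N[w]$. Since $\supp x$ is a clique, $x_a=0$. Sending $a\mapsto a$, $b\mapsto w$, $w\mapsto w$ and all other vertices to $0$ defines a homomorphism from $\fa_\Gamma$ to the free Lie algebra on $a,w$. It shows that $[w,[a,w]]$ and $[w,[a,b]]$ are nonzero.

The component of $[x,c]$ of multidegree $a+2w$ is $x_wc_{aw}[w,[a,w]]$. Hence $c_{aw}=0$, and so $b\neq w$. The component of multidegree $a+b+w$ is now $x_wc_{ab}[w,[a,b]]\neq0$. This contradiction proves the claim.

\smallskip
Fix $b\in S$, and put $s:=\varphi^{-1}(b-y')$ and $Y:=\varphi^{-1}(\Lambda(S))\subseteq C(x)$. For $\lambda\in\Lambda(S)$, the element $[b-y',\lambda]=[b,\lambda]$ commutes with $y-y'$. By the claim, $[s,Y]\subseteq[\Q^Z,\Q^Z]$. Write $s=s_1+s_2$ with $s_1\in\Q^Z$ and $s_2\in\Q^{V\setminus Z}$. As $Y\subseteq\Q^Z$, comparing multidegrees gives $[s_2,Y]=0$.

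Choose $v\in\supp x$ and put $s':=s_1-\sm(s_1)v\in C(x)$. Since $v$ commutes with $\Q^Z$, the element $s-s'$ commutes with $Y$. Therefore $b-y'-\varphi(s')$ commutes with $\Lambda(S)$. Here $\varphi(s')\in\Q(y-y')\oplus\Lambda(S)$, and both $y$ and $y'$ commute with $\Lambda(S)$. Discarding the coordinates at $y$ and $y'$, we obtain $t\in\Q^S$ with $\sm(t)=1$ that commutes with $\Lambda(S)$. Then $t$ commutes with all of $\Q^S=\Q t\oplus\Lambda(S)$, so any vertex in $\supp t$ is as desired.
\end{proof}

\section{Interplay: Twists \& groups}

Fix a twist $(u,v,U,W)$ of $\Gamma$. It is also a twist of $\Gamma^*$, and performing it again returns $\Gamma$. Let $\kappa$ be the linear involution of $\Lambda(V)$ induced by
\[
x\mapsto u+v-x\quad(x\in U),\qquad x\mapsto x\quad(x\in V\setminus U).
\]
Thus $\kappa$ negates the coordinates in $U$, and adds their sum to the coordinates at $u$ and at $v$.

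\begin{lemma}\label{lem:twistiso}
There is an isomorphism $\BB_\Gamma\to\BB_{\Gamma^*}$ that induces $\kappa$ on $\Lambda(V)$. In particular, $\kappa$ carries $R_\Gamma$ to $R_{\Gamma^*}$.
\end{lemma}

\begin{proof}
Define $h_n\colon V\to A_{\Gamma^*}$ by $h_n(x):=x^{-n}u^nv^n$ for $x\in U$, and $h_n(x):=x^n$ otherwise. Let $x\mapsto\bar x$ be the transposition of $u$ and $v$. For an edge $xy$ of $\Gamma$ we have
\[
h_n(x)h_n(y)^{-1}=
\begin{cases}
x^ny^{-n}&\text{if }x,y\notin U,\\
\bar x^{-n}\bar y^{n}&\text{if }x,y\notin W,\\
x^{-n}u^nv^ny^{-n}&\text{if }x\in U,\ y\in W.
\end{cases}
\]
In each line the letters commute in $A_{\Gamma^*}$, so $h_n(x)h_n(y)^{-1}=(h_1(x)h_1(y)^{-1})^n$. Hence the relations of Theorem~\ref{thm:DL} telescope, and $xy^{-1}\mapsto h_1(x)h_1(y)^{-1}$ defines a homomorphism $\BB_\Gamma\to\BB_{\Gamma^*}$ inducing $\kappa$.

The same construction gives a homomorphism in the other direction. Both composites fix the generators of the first two kinds. These generate, since $xy^{-1}=(xu^{-1})(uy^{-1})$ for every $U$--$W$ edge $xy$.
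\end{proof}

Call $S\subseteq V$ \emph{compatible} if it avoids $U$, avoids $W$, or contains both $u$ and $v$. Let $S^*$ be the image of $S$ under the transposition of $u$ and $v$ if $S$ meets $U$, and let $S^*:=S$ otherwise. On $\Lambda(V\setminus U)$ the map $\kappa$ is the identity, and on $\Lambda(V\setminus W)$ it is minus the transposition. Therefore
\begin{equation}\label{eq:kappa}
\kappa\Lambda(S)=\Lambda(S^*)\quad\text{for every compatible set }S.
\end{equation}

\begin{lemma}\label{lem:twistcliques}
An edge $uv$ and a partition $V\setminus\{u,v\}=U\sqcup W$ form a twist if and only if all maximal cliques $K$ of $\Gamma$ are compatible. In this case the maximal cliques of $\Gamma^*$ are the sets $K^*$.
\end{lemma}

\begin{proof}
If a clique meets both $U$ and $W$, then each of its vertices in $U\cup W$ is an end of a $U$--$W$ edge. Conversely, every $U$--$W$ edge lies in a maximal clique. This gives the equivalence.

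Each $K^*$ is a clique of $\Gamma^*$. If $M\supseteq K^*$ is a maximal clique of $\Gamma^*$, then likewise $M^*$ is a clique of $\Gamma$, and it contains $K$ by \eqref{eq:kappa}. So $M=K^*$. By symmetry, every maximal clique of $\Gamma^*$ has this form.
\end{proof}

\section{Recognition via maximum weight spanning trees}

In this section we prove Theorem~\ref{main:recognition}. The \emph{weight} of a nonzero vector $x\in\Lambda(V)$ is $\wt(x):=\dim C(x)-1$, and the weight of a basis is the sum of the weights of its elements. By Lemma~\ref{lem:centralizer},
\begin{equation}\label{eq:weights}
\wt(u-v)=
\begin{cases}
|N(u)\cap N(v)|&\text{if $uv$ is an edge,}\\
\max\{0,|N(u)\cap N(v)|-1\}&\text{if $uv$ is a non-edge.}
\end{cases}
\end{equation}

\subsection{Two double countings}
A basis $x_1,\dots,x_d$ of $\Lambda(V)$ is \emph{right-angled} if $R_\Gamma$ is spanned by some of the elements $x_i\wedge x_j$.

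\begin{lemma}\label{lem:count1}
Every basis of $\Lambda(V)$ has weight at most $2\dim R_\Gamma$, with equality if and only if it is right-angled.
\end{lemma}

\begin{proof}
Use the $x_i\wedge x_j$ with $i<j$ as a basis of $\bigwedge^2\Lambda(V)$. Choose a set $F$ of pairs $ij$ such that $R_\Gamma$ projects isomorphically onto the coordinates in $F$. Let $F_i$ be the set of pairs in $F$ that contain $i$. The subspace $R_i:=x_i\wedge C(x_i)$ of $R_\Gamma$ has dimension $\wt(x_i)$ and projects injectively into $\Q^{F_i}$. Hence
\[
\sum_i\wt(x_i)\leq\sum_i|F_i|=2|F|=2\dim R_\Gamma.
\]
If equality holds, then each $R_i$ projects onto $\Q^{F_i}$. The element of $R_\Gamma$ that projects to the unit vector at $ij\in F$ then lies in $R_i\cap R_j$, so it is $x_i\wedge x_j$. Thus the basis is right-angled. Conversely, for a right-angled basis, $F$ is the set of commuting pairs, and so $\wt(x_i)\geq|F_i|$.
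\end{proof}

The edges $uv$ of a spanning tree $T$ of the complete graph on $V$ give a basis of vectors $u-v$, and every basis consisting of differences of vertices arises in this way. We write $\wt(T)$ for its weight. The next lemma is the double counting of \cite[\S8.2]{AK25}, applied to closed neighborhoods.

\begin{lemma}\label{lem:count2}
If $\Gamma$ has a spanning tree $T$ with $\wt(T)=2\dim R_\Gamma$, then $\Gamma$ is dually chordal.
\end{lemma}

\begin{proof}
By \eqref{eq:weights} and Lemma~\ref{lem:cycles},
\[
\sum_{w\in V}|E(T[N[w]])|=\sum_{uv\in E(T)}|N[u]\cap N[v]|=\wt(T)+2(|V|-1)=2|E(\Gamma)|=\sum_{w\in V}(|N[w]|-1).
\]
So each of the forests $T[N[w]]$ is connected. A maximal clique $K$ equals $\bigcap_{w\in K}N[w]$, and hence induces a subtree of $T$.
\end{proof}

\subsection{From bases to trees}
If an element of a basis is a linear combination of some vectors, then one of these vectors can replace it in the basis. So the next lemma shows that some basis of maximum weight consists of differences of vertices.

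\begin{lemma}\label{lem:differences}
Every nonzero $x\in\Lambda(V)$ is a linear combination of vectors $u-v$ with $u,v\in V$ and $\wt(u-v)\geq\wt(x)$.
\end{lemma}

\begin{proof}
Use the notation of Lemma~\ref{lem:centralizer}, and put $\ell:=|S^\perp\setminus S|$. The centralizer of $x$ in $\Q^V$ has dimension $k+\ell$.

Suppose first that this centralizer is not contained in $\Lambda(V)$. Then $\wt(x)=k+\ell-2$. Two vertices in the same $S_i$ have at least $k+\ell-1$ common neighbors. Two vertices in different $S_i$ are adjacent and have at least $k+\ell-2$ common neighbors. By \eqref{eq:weights}, we may use all differences of vertices of $S$.

Otherwise $\ell=0$, the coordinates of $x$ sum to zero on each $S_i$, and $\wt(x)=k-1$. Then $x$ is a combination of differences $u-v$ with $u,v$ in the same $S_i$. As every $S_j$ has at least two elements, such $u,v$ have at least $2k-2$ common neighbors. So $\wt(u-v)\geq\max\{0,2k-3\}\geq k-1$.
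\end{proof}

\subsection{Proof of Theorem~\ref{main:recognition}}

\begin{proof}[Proof of Theorem~\ref{main:recognition}]
The implication (ii)$\to$(iii) is trivial. The first two claims below are known, see \cite{CR26} and \cite{KM98} respectively; we include short arguments.

\setcounter{claim}{0}
\begin{claim}
\textup{(i)} implies \textup{(ii)}.
\end{claim}

Let $T$ be a spanning tree in which all maximal cliques induce subtrees, and root it at a vertex $u$. Suppose that a child $v$ of $u$ has a nonempty set $U$ of proper descendants. By Lemma~\ref{lem:twistcliques}, $(u,v,U,V\setminus(U\cup\{u,v\}))$ is a twist. Reattaching the children of $v$ to $u$ gives a spanning tree of $\Gamma^*$ in which every $K^*$ induces a subtree, and in which $u$ has larger degree. Repeating this, we reach a cone. Now apply Lemma~\ref{lem:twistiso}.

\begin{claim}
\textup{(iii)} implies \textup{(iv)}.
\end{claim}

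Let $a,b$ be elements of a torsion-free nilpotent group. An even Artin relation $(ab)^k=(ba)^k$ implies $ab=ba$, since roots are unique. An odd Artin relation forces $\langle a,b\rangle$ to have cyclic abelianization, hence to be cyclic, and so it implies $a=b$. Given an Artin group, identify the generators joined by odd relations and replace the even relations by commutators. The result is a RAAG with the same torsion-free nilpotent quotients, and hence with the same $\gr_\Q$.

\begin{claim}
\textup{(iv)} implies \textup{(i)}.
\end{claim}

By (iv) and Theorem~\ref{thm:PS}, $\Lambda(V)$ has a right-angled basis, and $\fb_\Gamma$ is the free Lie algebra on $\Lambda(V)$ modulo the ideal generated by $R_\Gamma$. By Lemmas~\ref{lem:count1} and~\ref{lem:differences}, the complete graph on $V$ has a spanning tree $T$ with $\wt(T)=2\dim R_\Gamma$. Choose $T$ with as few non-edges of $\Gamma$ as possible.

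The basis given by $T$ is right-angled by Lemma~\ref{lem:count1}. So there are a graph $Y$ and a graded isomorphism $\fa_Y\to\fb_\Gamma$ that takes $V(Y)$ to this basis. Let $Y^+$ be the cone over $Y$ with apex $o$. Then $v\mapsto v-o$ identifies $\fa_Y$ with $\fb_{Y^+}$, and each $v-o$ is supported on a clique. Hence Lemma~\ref{lem:nonedge} applies to the isomorphism $\fb_{Y^+}\to\fb_\Gamma$ and to the non-edges of $\Gamma$ in $T$.

Suppose that $yy'$ is such a non-edge, and let $S:=N(y)\cap N(y')$. If $S=\emptyset$, then $\wt(y-y')=0$, and we take any $y$--$y'$ path in $\Gamma$. Otherwise Lemma~\ref{lem:nonedge} gives $z\in S$ adjacent to the rest of $S$, and we take the path $yzy'$; both its edges have weight at least $|S|-1=\wt(y-y')$. In either case some edge of the path can replace $yy'$ in $T$ without decreasing the weight. This contradicts the choice of $T$. So $T\subseteq\Gamma$, and Lemma~\ref{lem:count2} gives (i).
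\end{proof}

\section{From group isomorphisms to clique isomorphisms}\label{sec:straight}

A \emph{clique isomorphism} from $\Gamma$ to $\Delta$ is a linear bijection $\psi\colon\Lambda(V)\to\Lambda(V')$ that carries $R_\Gamma$ to $R_\Delta$ and satisfies $\psi\Lambda(K_i)=\Lambda(L_i)$ for all $i$, for suitable enumerations $K_1,\dots,K_r$ and $L_1,\dots,L_r$ of the maximal cliques of $\Gamma$ and $\Delta$. The map induced by a group isomorphism need not be of this kind. We show that it can be corrected.

\begin{theorem}\label{thm:straight}
If $\BB_\Gamma\cong\BB_\Delta$, then there is a clique isomorphism from $\Gamma$ to $\Delta$.
\end{theorem}

\subsection{Background: Pure elements}
The \emph{support} of $g\in A_\Delta$ is the set of vertices that occur in a cyclically reduced conjugate of $g$. An element $g\neq1$ is \emph{pure} if it is not a proper power and its support induces a graph with connected complement. We use the centralizer theorem in the following form.

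\begin{theorem}[Servatius \cite{Se89}]\label{thm:Servatius}
Every $g\neq 1$ in $A_\Delta$ is a product of nonzero powers of pairwise commuting pure elements, its \emph{pure factors}, and every element that commutes with $g$ commutes with its pure factors. If $p$ and $q\neq p^{\pm1}$ are pure, then they have no common nontrivial power. If moreover they commute, then their supports are disjoint and every vertex of one is adjacent to every vertex of the other.
\end{theorem}

\begin{theorem}[Kim--Koberda {\cite[Theorem~44]{KK14}}]\label{thm:KK}
Let $P$ be a finite set of pure elements of $A_\Delta$, no two of which have a common nontrivial power. Let $X$ be the graph on $P$ in which distinct elements are adjacent if they commute. Then $p\mapsto p^m$ defines an injective homomorphism $A_X\to A_\Delta$ for all large $m$.
\end{theorem}

\subsection{Mapping cliques into cliques}

\begin{lemma}\label{lem:into}
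If $\BB_\Gamma\cong\BB_\Delta$, then there is a graded isomorphism $\varphi\colon\fb_\Gamma\to\fb_\Delta$ such that for every clique $K$ of $\Gamma$ there is a clique $L$ of $\Delta$ with $\varphi\Lambda(K)\subseteq\Lambda(L)$.
\end{lemma}

\begin{proof}
Let $\theta\colon\BB_\Gamma\to\BB_\Delta$ be an isomorphism. Let $P$ consist of the pure factors of the elements $\theta(uv^{-1})$ with $uv\in E(\Gamma)$, one from each pair of inverses. Define $X$ as in Theorem~\ref{thm:KK}, and let $\iota\colon A_X\to A_\Delta$ be an embedding $p\mapsto p^m$.

For each generator $e=uv^{-1}$ we have written $\theta(e)$ as a product of powers of commuting elements of $P$. Let $\sigma(e)\in A_X$ be the same product of generators of $A_X$. Then $\iota(\sigma(e)^n)=\theta(e)^{mn}$ for all $n\in\Z$. Since $\iota$ is injective, the elements $\sigma(e)$ satisfy the relations of Theorem~\ref{thm:DL}. So $\sigma$ is a homomorphism $\BB_\Gamma\to A_X$, and it induces a graded homomorphism $\sigma\colon\fb_\Gamma\to\fa_X$. In degree one, write $\sigma(x)=\sum_{p\in P}\tau_p(x)p$. The edges of a clique give commuting generators of $\BB_\Gamma$, so Theorem~\ref{thm:Servatius} yields:
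\begin{equation}\label{eq:tracks}
\text{for each clique $K$ of $\Gamma$, the $p\in P$ with $\tau_p\neq0$ on $\Lambda(K)$ form a clique of $X$.}
\end{equation}

Call a family $(a_p)_{p\in P}$ of vectors in $\Q^{V'}$ \emph{admissible} if
\begin{enumerate}[label=(A\arabic*)]
\item $\supp a_p\subseteq(\supp a_q)^\perp$ for every edge $pq$ of $X$, and
\item $\varphi(x):=\sum_p\tau_p(x)a_p$ defines a bijection $\Lambda(V)\to\Lambda(V')$.
\end{enumerate}
The condition in (A1) is symmetric in $p$ and $q$. The images of the elements $p$ in the abelianization of $A_\Delta$ form an admissible family: (A1) holds by Theorem~\ref{thm:Servatius}, and $\varphi$ is the map induced by $\theta$.

\setcounter{claim}{0}
\begin{claim}
For every admissible family, $\varphi$ extends to a graded isomorphism $\fb_\Gamma\to\fb_\Delta$.
\end{claim}

By (A1), $p\mapsto a_p$ defines a homomorphism $\fa_X\to\fa_\Delta$. Its composite with $\sigma$ extends $\varphi$. By (A2) and Theorem~\ref{thm:PS}, the image of this composite is $\fb_\Delta$. Since $\BB_\Gamma\cong\BB_\Delta$, the algebras $\fb_\Gamma$ and $\fb_\Delta$ have the same finite dimension in each degree. The claim follows.

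\begin{claim}
There is an admissible family in which every $\supp a_p$ is a clique.
\end{claim}

Choose an admissible family with as few non-clique supports as possible, and suppose that $\supp a_p$ is not a clique. Put
\[
D:=\bigcup_{pq\in E(X)}\supp a_q,\qquad M:=D^\perp\supseteq\supp a_p,\qquad b:=\sm(a_p),\qquad t:=\tau_p\circ\varphi^{-1}.
\]
Replacing $a_p$ by a vector $a\in\Q^M$ with $\sm(a)=b$ preserves (A1). It composes $\varphi$ with the endomorphism $\lambda\mapsto\lambda+t(\lambda)(a-a_p)$ of $\Lambda(V')$, whose determinant is
\[
d(a):=1+t(a-a_p).
\]
So the new family is admissible whenever $d(a)\neq0$. By minimality, $d(a)=0$ for all such $a$ whose support is a clique.

If $b\neq0$, then $a_p$ is an affine combination of the vectors $by$ with $y\in M$. This is impossible, because $d$ is affine and $d(a_p)=1$. Hence $b=0$. Now $d(0)=0$ gives $t(a_p)=1$, so $d(a)=t(a)$ on $\Lambda(M)$. Thus $t$ is constant on each component of $\Delta[M]$, but not on $M$. Choose $y,y'\in M$ with $t(y)\neq t(y')$. They lie in different components of $\Delta[M]$. Since $\Delta$ is connected, $M\neq V'$, and so $D\neq\emptyset$. Since $y,y'\in D^\perp$ are non-adjacent, neither lies in $D$. Therefore
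\[
\emptyset\neq D\subseteq S:=N(y)\cap N(y').
\]

Replace $a_p$ by $y-y'$. As $d(y-y')\neq0$, this family is admissible. Let $\varphi'$ be its isomorphism, and put $x:=\varphi'^{-1}(y-y')$. We show that $\supp x$ is a clique.

Let $F$ be the set of edges $uv$ of $\Gamma$ with $\tau_p(u)\neq\tau_p(v)$. It is nonempty, since $\tau_p\neq0$ and $\Gamma$ is connected. For $uv\in F$, \eqref{eq:tracks} shows that $\varphi'(u-v)$ lies in $\Q(y-y')+\Q^D$, so it commutes with $y-y'$. Hence $x\in C(u-v)$, that is,
\begin{equation}\label{eq:suppx}
\supp x\subseteq N[u]\cap N[v]\quad\text{for all }uv\in F.
\end{equation}
Let $w\in\supp x$, and take any $uv\in F$. The value $\tau_p(w)$ differs from $\tau_p(u)$ or from $\tau_p(v)$, so $w$ is itself an end of an edge in $F$. Applying \eqref{eq:suppx} to that edge gives $\supp x\subseteq N[w]$. So $\supp x$ is a clique.

By Lemma~\ref{lem:nonedge}, there is $z\in S\cap S^\perp$. Then $z\in D^\perp=M$, so $yzy'$ is a path in $\Delta[M]$. This contradiction proves the claim.

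\smallskip
Take a family as in Claim~2 and a clique $K$ of $\Gamma$. By \eqref{eq:tracks} and (A1), the union of the sets $\supp a_p$ with $\tau_p\neq0$ on $\Lambda(K)$ is a clique $L$. We have $\varphi\Lambda(K)\subseteq\Lambda(L)$, as desired.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:straight}}

\begin{proof}[Proof of Theorem~\ref{thm:straight}]
Apply Lemma~\ref{lem:into} in both directions to obtain $\varphi\colon\fb_\Gamma\to\fb_\Delta$ and $\varphi'\colon\fb_\Delta\to\fb_\Gamma$. The automorphism $\alpha:=\varphi'\varphi$ maps each $\Lambda(K_i)$ into some $\Lambda(K_j)$.

By downward induction on $d$, it permutes the spaces $\Lambda(K_i)$ of dimension $d$. Indeed, if it mapped $\Lambda(K_i)$ into a space $\Lambda(K_j)$ of larger dimension, then $\Lambda(K_j)=\alpha\Lambda(K_l)$ for some $l$ by induction, and we would have $K_i\subsetneq K_l$.

Now choose maximal cliques $L$ and $K_j$ with $\varphi\Lambda(K_i)\subseteq\Lambda(L)$ and $\varphi'\Lambda(L)\subseteq\Lambda(K_j)$. By the above, $\alpha\Lambda(K_i)=\Lambda(K_j)$, so both inclusions are equalities. Thus $\varphi$ induces an injection from the maximal cliques of $\Gamma$ to those of $\Delta$. By symmetry it is a bijection. Being a Lie algebra isomorphism, $\varphi$ also carries $R_\Gamma$ to $R_\Delta$.
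\end{proof}

\section{From clique isomorphisms to twists}\label{sec:twisting}

It remains to prove the following combinatorial statement.

\begin{theorem}\label{thm:twisting}
If there is a clique isomorphism from $\Gamma$ to $\Delta$, then $\Gamma$ and $\Delta$ are twist-equivalent.
\end{theorem}

\subsection{Decompositions into prime pieces}
A \emph{decomposition} of $\Gamma$ is a family of sets $B_1,\dots,B_m\subseteq V$, its \emph{pieces}, each of size at least two, such that
\[
\Lambda(S)=\bigoplus_{j}\Lambda(S\cap B_j)\quad\text{for $S=V$ and for every maximal clique $S$.}
\]
For $S=V$ this says that the incidence graph $T$ of vertices and pieces is a tree. A difference $p-q$ then decomposes as the sum of the consecutive differences along the $p$--$q$ path in $T$. So the remaining conditions say that a maximal clique contains all vertices of $\Gamma$ on the path in $T$ between any two of its elements.

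A maximal clique $K$ \emph{uses} $B_j$ if $|K\cap B_j|\geq2$. The \emph{gate} $\pi_j(p)$ of $p\in V$ is the vertex of $B_j$ nearest to $p$ in $T$. The \emph{branches} at $B_j$ are the components obtained from $T$ by deleting the node $B_j$ and its neighbors. Every branch contains exactly one piece that meets $B_j$, its \emph{first piece}, and this meets $B_j$ in one vertex, the \emph{root} of the branch. The root does not belong to the branch. The description by paths in $T$ gives:
\begin{enumerate}[label=(D\arabic*)]
\item The map $\pi_j$ is constant on every other piece $B_k$; we denote its value by $\pi_j(B_k)$.
\item If a maximal clique $K$ uses $B_j$, then $\pi_j(K)=K\cap B_j$. Otherwise $\pi_j$ is constant on $K$.
\item A maximal clique with vertices both inside and outside a branch contains the root and uses the first piece of that branch.
\end{enumerate}

A piece $B$ is \emph{prime} if, for every $w\in B$, the spaces $\Lambda(K_i\cap B)$ with $w\notin K_i$ span $\Lambda(B\setminus\{w\})$. Equivalently, these sets $K_i\cap B$ form a connected hypergraph on $B\setminus\{w\}$.

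\begin{lemma}\label{lem:prime}
Every connected graph has a decomposition into prime pieces. A piece $B$ is prime if and only if the vector space $\Lambda(B)$, equipped with the subspaces $\Lambda(K_i\cap B)$, is indecomposable.
\end{lemma}

\begin{proof}
If $B$ is not prime, then for some $w\in B$ we can partition $B\setminus\{w\}$ into nonempty sets $U$ and $W$ such that every maximal clique meeting both contains $w$. Then $\Lambda(B)=\Lambda(U\cup\{w\})\oplus\Lambda(W\cup\{w\})$, and every $\Lambda(K_i\cap B)$ splits accordingly. We may thus replace $B$ by two smaller pieces. Starting from the single piece $V$, we arrive at prime pieces.

Suppose that $B$ is prime, and let $\alpha$ be an endomorphism of $\Lambda(B)$ preserving every $\Lambda(K_i\cap B)$. Its coordinate function at $w$ is constant on $K_i\cap B$ whenever $w\notin K_i$, so it has the form $c_w1_w$. Then $\alpha(p-q)=c_pp-c_qq$, which forces $c_p=c_q$. So $\alpha$ is a scalar, and indecomposability follows.
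\end{proof}

\begin{lemma}\label{lem:KS}
Suppose that there is a clique isomorphism from $\Gamma$ to $\Delta$, and let $(B_j)$ and $(B'_j)$ be decompositions of $\Gamma$ and $\Delta$ into prime pieces. After renumbering the pieces, there is a clique isomorphism $\psi$ with $\psi\Lambda(B_j)=\Lambda(B'_j)$ for all $j$.
\end{lemma}

\begin{proof}
Let $\psi_0$ be the given clique isomorphism. Finite-dimensional vector spaces with $r$ distinguished subspaces are quiver representations, so the Krull--Schmidt theorem applies to them. Together with Lemma~\ref{lem:prime}, it gives a linear bijection $\psi$ with $\psi\Lambda(K_i)=\Lambda(L_i)$ and $\psi\Lambda(B_j)=\Lambda(B'_j)$ for all $i$ and $j$.

It remains to show that $\alpha:=\psi_0^{-1}\psi$ preserves $R_\Gamma$. Since $\alpha$ preserves each $\Lambda(K_i)$, its coordinate function $f_w$ is constant on every maximal clique that avoids $w$. Let $ww'$ be a non-edge. Then $f_w$ is constant on $N[w']$, and we normalize it to vanish there. If $f_{w'}$ differs at the ends of an edge, then both ends lie in $N[w']$. So every term in the second formula for $\area_\gamma(f_w,f_{w'})$ is zero, and \eqref{eq:area} holds.
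\end{proof}

A twist of $\Delta$ \emph{respects} a decomposition $(B'_j)$ if all pieces are compatible with it. By \eqref{eq:kappa} and Lemma~\ref{lem:twistcliques}, the sets $(B'_j)^*$ then form a decomposition of $\Delta^*$. By Lemma~\ref{lem:prime}, prime pieces stay prime. If $\psi$ is as in Lemma~\ref{lem:KS}, then so is $\kappa\psi$ for $\Delta^*$, by Lemma~\ref{lem:twistiso}. We always carry the enumerations of maximal cliques and pieces along such twists.

\subsection{Aligning the pieces}
Decompositions $B_1,\dots,B_m$ of $\Gamma$ and $B'_1,\dots,B'_m$ of $\Delta$ are \emph{aligned} if there are bijections $\beta_j\colon B_j\to B'_j$ such that
\[
\beta_j(K_i\cap B_j)=L_i\cap B'_j\quad\text{whenever $K_i$ uses $B_j$ or $L_i$ uses $B'_j$.}
\]

\begin{lemma}\label{lem:uncross}
If there is a clique isomorphism from $\Gamma$ to $\Delta$, then after finitely many twists of $\Delta$ the two graphs have aligned decompositions.
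\end{lemma}

\begin{proof}
Take decompositions into prime pieces and $\psi$ as in Lemma~\ref{lem:KS}. Note that $\psi\Lambda(K_i\cap B_j)=\Lambda(L_i\cap B'_j)$, so $K_i$ uses $B_j$ if and only if $L_i$ uses $B'_j$.

Consider corresponding pieces $B=B_j$ and $B'=B'_j$, with gate maps $\pi$ and $\pi'$. For $y\in B'$, let $f_y$ be the restriction to $B$ of the coordinate function of $\psi$ at $y$. Since $B'$ is prime, the hyperplane $\ker f_y$ of $\Lambda(B)$ is spanned by the spaces $\Lambda(K_i\cap B)$ with $y\notin L_i$. So these sets $K_i\cap B$ form a hypergraph on $B$ with exactly two components. We call this bipartition of $B$ the \emph{cut of $y$}. Both its sides are connected in $\Gamma$, and up to a constant
\[
f_y=a_ys_y,\qquad a_y>0,
\]
where $s_y$ is $1$ on one side and $-1$ on the other. Extend $s_y$ to $V$ by composing with $\pi$. By (D1) and (D2), $s_y$ is constant on every other piece $B_k$ and on every $K_i$ with $y\notin L_i$. We write $s_y(B_k)$ and $s_y(K_i)$ for these values.

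Let $\Phi$ be the sum, over all $j$ and all $y\in B'_j$, of the number of pairs of vertices of $B_j$ separated by the cut of $y$. Apply twists respecting the decomposition so that $\Phi$ becomes as small as possible. The cuts of $y,z\in B'$ \emph{cross} if $(s_y,s_z)$ takes all four values on $B$. We show in three claims that this cannot happen. Suppose that the cuts of $y$ and $z$ cross.

\setcounter{claim}{0}
\begin{claim}
The vertices $y$ and $z$ are adjacent.
\end{claim}

Take a closed walk $\gamma$ in $\Gamma[B]$ through vertices where $(s_y,s_z)$ equals $(1,1)$, $(1,-1)$, $(-1,-1)$ and $(-1,1)$, in this order. We can choose its four segments within the sides $s_y=1$, $s_z=-1$, $s_y=-1$ and $s_z=1$, respectively. They contribute $-4,0,-4,0$ to the second formula for $\area_\gamma(s_y,s_z)$. So $\area_\gamma(f_y,f_z)\neq0$, and the claim follows from \eqref{eq:area}.

\smallskip
Let $g$ be the linear form on $\Lambda(B')$ with $g\circ\psi=s_ys_z$, where the product is taken pointwise. If $z\notin L_i$, then $s_ys_z=s_z(K_i)s_y$ on $K_i$. Hence
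\begin{equation}\label{eq:g}
g-\frac{s_z(K_i)}{a_y}\,1_y\ \text{ is constant on $L_i\cap B'$ whenever $z\notin L_i$,}
\end{equation}
and the same holds with $y$ and $z$ exchanged.

\begin{claim}
We have $a_y=a_z=:a$ and $g(y)=g(z)$, and the values of $g$ on $B'\setminus\{y,z\}$ are $g(y)\pm1/a$.
\end{claim}

As the cuts cross, the functions $1,s_y,s_z,s_ys_z$ are linearly independent on $B$. So $g$ takes at least two values on $B'\setminus\{y,z\}$. Let $Z$ be one of its level sets there. Since $B'$ is prime, some $L_i$ avoiding $z$ meets both $Z$ and $B'\setminus Z$. By \eqref{eq:g}, this $L_i$ contains $y$, and the value of $g$ on $Z$ is one of $g(y)\pm1/a_y$. By symmetry it is also one of $g(z)\pm1/a_z$. So these two pairs of numbers coincide, which proves the claim.

\smallskip
Normalize $g(y)=g(z)=0$, and define $\varepsilon\colon V'\setminus\{y,z\}\to\{\pm1\}$ as follows. On $B'\setminus\{y,z\}$, let $\varepsilon:=-ag$. On a branch at $B'$ with root $x$ and first piece $B'_k$, let $\varepsilon$ have the constant value
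\[
\varepsilon(x)\ \text{ if }x\notin\{y,z\},\qquad s_z(B_k)\ \text{ if }x=y,\qquad s_y(B_k)\ \text{ if }x=z.
\]
Put $U:=\varepsilon^{-1}(1)$ and $W:=\varepsilon^{-1}(-1)$.

\begin{claim}
$(y,z,U,W)$ is a twist of $\Delta$ that respects the decomposition and decreases $\Phi$.
\end{claim}

The piece $B'$ contains $y$ and $z$, and every other piece avoids $U$ or $W$. So all pieces are compatible. Next, let $L_i$ be a maximal clique that does not contain both $y$ and $z$. We show that $\varepsilon$ is constant on $L_i\setminus\{y,z\}$.

Suppose that $L_i$ contains neither. If it meets a branch rooted at $y$ or $z$, then it lies in that branch by (D3). Otherwise $\varepsilon=\varepsilon\circ\pi'$ on $L_i$, and $\varepsilon$ is constant on $\pi'(L_i)$ by (D2) and \eqref{eq:g}.

By symmetry, it remains to treat $y\in L_i$ and $z\notin L_i$. Let $x\in L_i\setminus\{y\}$. If $\pi'(x)\neq y$, then $\pi'(x)\in L_i$ by (D2), and \eqref{eq:g} gives $\varepsilon(x)=\varepsilon(\pi'(x))=s_z(K_i)$. If $\pi'(x)=y$, then $L_i$ uses the first piece $B'_k$ of the branch containing $x$, by (D3). Then $K_i$ meets $B_k$, so $\varepsilon(x)=s_z(B_k)=s_z(K_i)$ again. By Claim~1 and Lemma~\ref{lem:twistcliques}, we have a twist.

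Now replace $\psi$ by $\kappa\psi$. On a piece other than $B'$, the map $\kappa$ is, up to sign, induced by a bijection of vertices, so the cuts are unchanged. For $x\in B'\setminus\{y,z\}$, the function $f_x$ changes at most by its sign. To each of $f_y$ and $f_z$ we add $1_U\circ\psi$. On $B'$ we have $1_U=\frac12(1-ag-1_y-1_z)$, so up to a constant
\[
1_U\circ\psi=-\tfrac a2(s_ys_z+s_y+s_z)\quad\text{on }B.
\]
Up to constants, $f_y$ and $f_z$ therefore become $\frac a2(1+s_y)(1-s_z)$ and $\frac a2(1-s_y)(1+s_z)$. The two new cuts split off the sets where $(s_y,s_z)$ equals $(1,-1)$ and $(-1,1)$, respectively. A pair of vertices with values $(1,1)$ and $(-1,-1)$ was separated by both old cuts and is separated by neither new one. Every other pair is separated as often as before. So $\Phi$ decreases, and the claim is proved.

\smallskip
By the minimality of $\Phi$, no two cuts in a piece cross. It remains to find the bijections.

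\begin{claim}
There are a bijection $\beta\colon B\to B'$ and $c\neq0$ with $\psi(p-q)=c(\beta(p)-\beta(q))$ for all $p,q\in B$.
\end{claim}

Let $n:=|B|=|B'|$. The case $n=2$ is trivial, so let $n\geq3$. Fix $p_0\in B$, and let $A_y$ be the side of the cut of $y$ that avoids $p_0$. Any two of these sets are nested or disjoint. Up to scaling, the only linear relation among the forms $f_y$ is $\sum_yf_y=0$. So the $n$ functions $1_{A_y}$ are linearly dependent, while any $n-1$ of them are independent. In particular, the sets $A_y$ are distinct.

If each $A_y$ had an element lying in none of the sets $A_z\subsetneq A_y$, the functions would be independent. So some $A_y$ is a disjoint union of other sets $A_z$. This linear relation must involve all $n$ sets. As $|B\setminus\{p_0\}|=n-1$, the other sets are the singletons of $B\setminus\{p_0\}$, and $A_y=B\setminus\{p_0\}$. Hence there is a bijection $\beta$ with $f_{\beta(p)}=c_p1_p$ up to constants. Then $\psi(p-q)=c_p\beta(p)-c_q\beta(q)$, so all $c_p$ are equal. This proves the claim.

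\smallskip
Claim~4 gives $\Lambda(\beta(K_i\cap B))=\Lambda(L_i\cap B')$ for all $i$. So the decompositions are aligned.
\end{proof}

\subsection{Regluing the pieces}
In this subsection the pieces need not be prime. Let $(B_j)$ and $(B'_j)$ be aligned decompositions, with incidence trees $T$ and $T'$. The \emph{target} of a branch at $B'_j$ with first piece $B'_k$ is the vertex $\beta_j(\pi_j(B_k))$ of $B'_j$. It records where $\Gamma$ would attach this branch.

\begin{lemma}\label{lem:reroot}
Fix $j$. By twists that respect the decomposition, we can reattach every branch at $B'_j$ to its target, changing nothing else. The decompositions remain aligned.
\end{lemma}

Here, to \emph{reattach} a branch is to replace its root by another vertex of $B'_j$ in its first piece $B'_k$, and to adjust $\beta_k$ accordingly.

\begin{proof}
Let $u,v\in B'_j$ be distinct, and let $U$ be the set of vertices in branches with root $u$ and target $v$. It suffices to reattach these branches. We first show:
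\begin{equation}\label{eq:reroot}
\text{every $L_i$ that meets both $U$ and $V'\setminus(U\cup\{u\})$ contains $u$ and $v$.}
\end{equation}
By (D3), such an $L_i$ contains $u$ and uses the first piece $B'_k$ of a branch with target $v$. Let $q\in L_i\setminus(U\cup\{u\})$. If the gate of $q$ in $B'_j$ is not $u$, then $L_i$ uses $B'_j$ by (D2), and so $K_i$ uses $B_j$. Otherwise $q$ lies in a branch with root $u$ and a different target. Then $L_i$ uses its first piece $B'_l$, so $K_i$ meets both $B_k$ and $B_l$, where $\pi_j(B_k)\neq\pi_j(B_l)$. Again $K_i$ uses $B_j$, by (D2). In both cases $K_i$ meets $B_k$, so (D2) gives $\pi_j(B_k)\in K_i$. Thus $v=\beta_j(\pi_j(B_k))\in L_i$, proving \eqref{eq:reroot}.

If $uv$ is an edge, then $(u,v,U,V'\setminus(U\cup\{u,v\}))$ is a twist by \eqref{eq:reroot}. Every piece avoids $U$ or lies in $U\cup\{u\}$. So this twist respects the decomposition and reattaches the branches as required.

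If $uv$ is a non-edge, then \eqref{eq:reroot} shows that $u$ is the only neighbor of $U$ outside $U$. Hence $\Delta-U$ is connected. We move $U$ along a $u$--$v$ path in $\Delta-U$, using one such twist for each edge.

By \eqref{eq:kappa}, each of these twists replaces every intersection $L_i\cap B'_k$ of size at least two by $(L_i\cap B'_k)^*$, and creates no new such intersections. So the decompositions remain aligned.
\end{proof}

\begin{lemma}\label{lem:reglue}
Graphs with aligned decompositions are twist-equivalent.
\end{lemma}

\begin{proof}
We use induction on the number $m$ of pieces. If $m=1$, then $\beta_1$ maps each $K_i$ onto $L_i$, so it is a graph isomorphism. Let $m\geq2$, and number the pieces so that $B_1$ and $B_2$ share a vertex $w$.

Let $B'_1=B'_{j_0},B'_{j_1},\dots,B'_{j_k}=B'_2$ be the pieces on the path from $B'_1$ to $B'_2$ in $T'$, and suppose that $k\geq2$. Then
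\[
\pi_{j_l}(B_{j_{l-1}})=\pi_{j_l}(B_{j_{l+1}})\quad\text{for some }0<l<k.
\]
Indeed, otherwise the paths in $T$ between consecutive pieces $B_{j_l}$ would concatenate without backtracking. They would then form a path from $B_1$ to $B_2$ other than $B_1wB_2$, which is impossible in a tree. Apply Lemma~\ref{lem:reroot} at $B'_{j_l}$. Afterwards $B'_{j_{l-1}}$ and $B'_{j_{l+1}}$ share a vertex, so $k$ has decreased.

We may therefore assume that $B'_1$ and $B'_2$ meet. Apply Lemma~\ref{lem:reroot} at $B'_1$ and then at $B'_2$. Now their common vertex is $\beta_1(w)=\beta_2(w)$, so $\beta_1$ and $\beta_2$ combine to a bijection $B_1\cup B_2\to B'_1\cup B'_2$. Merge these two pieces in both decompositions. Since
\[
\Lambda(K_i\cap(B_1\cup B_2))=\Lambda(K_i\cap B_1)\oplus\Lambda(K_i\cap B_2),
\]
and likewise in $\Delta$, we obtain aligned decompositions with $m-1$ pieces.
\end{proof}

\subsection{Proof of Theorem~\ref{main:classification}}
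Theorem~\ref{thm:twisting} is the combination of Lemmas~\ref{lem:uncross} and~\ref{lem:reglue}.

\begin{proof}[Proof of Theorem~\ref{main:classification}]
Lemma~\ref{lem:twistiso} shows that (ii) implies (i). Theorems~\ref{thm:straight} and~\ref{thm:twisting} give the converse.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:manifold}]
The graph $\Delta$ is connected, since $\BB_\Delta$ is finitely generated. A twist with $U$ or $W$ empty returns an isomorphic graph. So by Theorem~\ref{main:classification} it suffices to exclude twists $(u,v,U,W)$ of $\Gamma$ with $U$ and $W$ nonempty.

An arc does not separate a closed connected manifold, so $\Gamma-\{u,v\}$ is connected. Hence there is a $U$--$W$ edge. A facet $K$ containing this edge contains $u$, by Lemma~\ref{lem:twistcliques}. The face $K\setminus\{u\}$ lies in a second facet, which meets $U$ and $W$ but avoids $u$. This contradicts Lemma~\ref{lem:twistcliques}.
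\end{proof}

\section{Future work}

\subsection{Coarser invariants}
Theorem~\ref{main:recognition} needs only the Lie algebra. In the proof of Theorem~\ref{thm:straight}, the group isomorphism itself is used only to construct $\sigma$ and a first admissible family.

\begin{question}
If $\fb_\Gamma\cong\fb_\Delta$ as graded Lie algebras, must $\Gamma$ and $\Delta$ be twist-equivalent?
\end{question}

\subsection{Complexity}
By Droms's theorem applied to cones, deciding whether $\BB_\Gamma\cong\BB_\Delta$ is at least as hard as graph isomorphism.

\begin{question}
Does twist-equivalence reduce to graph isomorphism in polynomial time?
\end{question}

\end{document}
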